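\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{label=\rm{(\arabic*)}}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{maincor}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\newcommand\kk{{\mathbf k}}
\newcommand\A{{\mathbb A}}
\newcommand\Ga{{\mathbb G}_a}
\newcommand\Gm{{\mathbb G}_m}
\newcommand\D{{\mathcal D}}
\newcommand\eps{\varepsilon}

\title{Moduli of Daigle--Freudenburg polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The polynomials $v_{P,n}=y+x^n(xz+y(yu+P(z)))$ define $\A^2$-fibrations over $\A^2$, which Blanc and Poloni described over the punctured plane by explicit transition functions. We take up their classification under arbitrary automorphisms of $\A^4$, over any field. If $\deg P\ge 2n+1$, then $v_{P,n}$ is not a variable, and its class determines $n$ and $\deg P$. If $\deg P\ge\max(3n,4)$, its class also determines $P$, up to a scalar, an affine substitution and terms of degree at most one. We obtain families, with arbitrarily many moduli, of $1$-stable variables in four indeterminates and of embeddings of $\A^3$ into $\A^4$. The case of the first V\'en\'ereau polynomial is not decided.
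\end{abstract}

\maketitle

\section{Introduction}

The ground field $\kk$ is arbitrary, unless the contrary is stated.

According to the Dolgachev--Weisfeiler conjecture \cite[Conjecture 3.8.5]{DW}, a family of affine spaces over a normal base should be locally trivial in the Zariski topology. A classical test for it is the family of $\A^2$-fibrations
\[\pi_{P,n}=(x,v_{P,n})\colon\A^4\to\A^2,\qquad v_{P,n}=y+x^n\bigl(xz+y(yu+P(z))\bigr),\]
of Daigle and Freudenburg \cite{DF}. Here $n\ge1$, and $P\in\kk[z]$ has degree at least two. One finds the V\'en\'ereau polynomials \cite{Ven} for $P=z^2$, and an example of Bhatwadekar and Dutta \cite{BD} for $P=z^2+z$ and $n=1$. The fibre over the origin is always the plane
\[L=\{x=y=0\}\subset\A^4.\]

Extending work of Kaliman and Zaidenberg \cite{KZ}, Blanc and Poloni proved \cite[Theorem 1]{BP} that, over $\A^2_*=\A^2\setminus\{(0,0)\}$, the map $\pi_{P,n}$ is a bundle $X_f\to\A^2_*$. With coordinates $a,b$ on the base, this bundle is glued from trivial ones over $\{a\neq0\}$ and $\{b\ne0\}$ by the map $(x,y)\mapsto(x,y+f)$, where
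\[f=f_{P,n}=\frac{x}{ab^2}-\frac{1}{ab^N}\cdot\frac{b^N-(a^nx)^N}{b-a^nx}\,P\Bigl(\frac xa\Bigr),\qquad Nn>\deg P.\]
They also showed that the trivial bundles $X_f$ are those given by their bivariables \cite[Theorem 2]{BP}, and that every $v_{P,n}$ becomes a $\kk[x]$-variable once one indeterminate is adjoined \cite[Proposition 2.3]{BP}. The fibration $\pi_{P,n}$ is trivial if $n>\deg P$, and also if $n=\deg P=2$ and $\mathrm{char}(\kk)\ne2$ (see \cite{Ven,Lewis} and \cite[Section 4]{BP}). These results produce isomorphisms, but give no means of telling two members of the family apart.

In positive characteristic, nontrivial $\A^2$-fibrations go back to Asanuma \cite{Asa}; see also \cite{Gup}. In characteristic zero, the conjecture was recently disproved by OpenAI \cite{OAI1} with $\A^3$-fibrations. A second preprint \cite{OAI2} gives one polynomial in $\mathbb C[x_1,\dots,x_4]$ that is a $1$-stable variable but not a variable. Asok, Dubouloz, Wendt and Wittich \cite{ADWW} have since constructed families of $\A^3$-fibrations with arbitrarily many parameters, whose total spaces are pairwise non-isomorphic.

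The aim of this paper is to distinguish the $v_{P,n}$ from one another. The total space is always $\A^4$, so we need an invariant of the function itself. We use a relative form of the Derksen invariant \cite{Der}.

\begin{definition}
Two polynomials $v,v'\in\kk[x,y,z,u]$ are \emph{equivalent} if $v'\circ\phi=\lambda v+\mu$ for some automorphism $\phi$ of $\A^4$ and some $\lambda\in\kk^*$, $\mu\in\kk$.

We denote by $\D(v)$ the subalgebra of $\kk[x,y,z,u]$ generated by the rings of invariants of all nontrivial $\Ga$-actions on $\A^4$ that leave $v$ invariant.
\end{definition}

The automorphism $\phi$ is not required to fix $x$. It satisfies $\phi^*\D(v')=\D(v)$. The first step, carried out in Section~\ref{Sec:Degree}, is the following.

\begin{theorem}\label{Thm:Invariant}
If $\deg P\ge2n+1$, then every element of $\D(v_{P,n})$ is constant on $L$. Consequently, $v_{P,n}$ is not a variable of $\kk[x,y,z,u]$, the fibration $\pi_{P,n}$ is trivial over no neighbourhood of the origin, and the bundle $X_{f_{P,n}}$ is trivialised by no bivariable.
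\end{theorem}

Its proof follows the method of leading forms of \cite{ML,Der,DHM}. As in \cite{OAI1,OAI2}, an invariant of positive degree forces the limiting action to fix a specific element, and a rigidity statement then excludes this. (Theorem~\ref{Thm:Invariant} contradicts the claim of the preprint \cite{Dub}, whose error is acknowledged in \cite[Section 2.7]{ADWW}.)

We do not compute $\D(v_{P,n})$. We only place it between an explicit subalgebra and the ring of elements of non-positive degree. In Section~\ref{Sec:Classification}, we show that these two bounds are close enough to recover $n$ and $P$. This is our main result. To state it, we call a polynomial \emph{normalised} if it has the form $z^d+c_{d-2}z^{d-2}+\dots+c_2z^2$ with $d\ge3$ nonzero in $\kk$.

\begin{theorem}\label{Thm:Classification}
Let $P,Q\in\kk[z]$ satisfy $d=\deg P\ge2n+1$ and $\deg Q\ge2m+1$.
\begin{enumerate}
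\item\label{Cl1} If $v_{P,n}$ and $v_{Q,m}$ are equivalent, then $m=n$ and $\deg Q=d$.
\item\label{Cl2} If they are equivalent and $d\ge\max(3n,4)$, then there exist $\alpha,\kappa\in\kk^*$ and $\gamma\in\kk$ such that $Q(\alpha z+\gamma)-\kappa P(z)$ has degree at most $1$.
\item\label{Cl3} Suppose that $\kk$ is algebraically closed, that $P$ and $Q$ are normalised, and that $d\ge3n$. Then $v_{P,n}$ and $v_{Q,m}$ are equivalent if and only if $m=n$ and $Q(\alpha z)=\alpha^dP(z)$ for some $\alpha\in\kk^*$.
\end{enumerate}
\end{theorem}

For $n=1$, this classifies the $v_{P,1}$ for all normalised $P$. In general it has the following consequence.

\begin{maincor}\label{Cor:Moduli}
Let $\kk$ be algebraically closed, and let $d\ge\max(3n,4)$ be nonzero in $\kk$. The normalised polynomials $P$ of degree $d$ form a space $\A^{d-3}$, on which $\Gm$ acts by $c_i\mapsto\alpha^{d-i}c_i$.
\begin{enumerate}
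\item The $v_{P,n}$ are $1$-stable variables and are not variables. Their equivalence classes are exactly the $\Gm$-orbits.
\item The hypersurfaces $\{v_{P,n}=0\}\subset\A^4$ are all isomorphic to $\A^3$. One is sent onto another by an automorphism of $\A^4$ if and only if the parameters lie in the same orbit.
\item Parameters in distinct orbits give non-isomorphic $\A^2$-bundles $X_{f_{P,n}}\to\A^2_*$.
\end{enumerate}
\end{maincor}

There are thus $d-4$ moduli in degree $d$. We know of no earlier continuous family of inequivalent stable variables in four indeterminates in characteristic zero.

These results fall short of a classification of the whole family. Theorem~\ref{Thm:Classification} does not say whether the three coefficients removed by the normalisation matter, and for $\deg P<3n$ it recovers only part of $P$ (see Remark~\ref{Rem:Partial}). More importantly, we decide the triviality of $\pi_{P,n}$ in no new case with $n\le\deg P\le2n$, a range that contains the first V\'en\'ereau polynomial. In Section~\ref{Sec:Small}, we show that the first assertion of Theorem~\ref{Thm:Invariant} fails whenever $\deg P\le2n-1$. It also fails for the first V\'en\'ereau polynomial over $\mathbb C$.

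\section{Coordinates over the two charts}\label{Sec:Charts}

We fix $n\ge1$ and a polynomial $P$ of degree $d\ge2$ with leading coefficient $c$. In the ring $B=\kk[x,y,z,u]$, we set
\[a=x,\qquad p=yu+P(z),\qquad w=az+yp,\qquad b=v_{P,n}=y+a^nw.\]
The ideal of $L$ is $(a,b)$. We write $\D=\D(b)$ and $\tilde P=a^dP(w/a)\in\kk[a,w]$. Expanding $P(z+h)=\sum_jP_j(z)h^j$, we define
\begin{equation}\label{eq:t}
t=a^du-\sum_{j=1}^da^{d-j}y^{j-1}p^jP_j(z)\in B.
\end{equation}
Since $w/a=z+yp/a$, we have the relations
\begin{equation}\label{eq:rel}
y=b-a^nw,\quad a^dp=yt+\tilde P,\quad az=w-yp,\quad yu=p-P(z).
\end{equation}
The first half of the next lemma is essentially \cite[Lemma 2.1]{BP}.

\begin{lemma}\label{Lem:Charts}
We have $B_a=\kk[a^{\pm1},b,w,t]$ and $B_b=\kk[b^{\pm1},a,w,t,z]$. In particular, $a,b,w,t$ are algebraically independent.
\end{lemma}

\begin{proof}
By \eqref{eq:rel}, the ring $\kk[a^{\pm1},b,w,t]$ contains $y$, $p$ and $z$. By \eqref{eq:t}, it then contains $u$.

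The ring $\kk[b^{\pm1},a,w,t,z]$ contains $y$, and the elements $a^d$ and $y$ generate its unit ideal. It contains $a^dp$ and $yp$, hence $p$. It then contains $a^du$ and $yu$, hence $u$.
\end{proof}

We now list some elements of $\D$.

\begin{lemma}\label{Lem:Generic}
If $G,H\in B$ generate $B\otimes_{\kk[a,b]}\kk(a,b)$ over $\kk(a,b)$, then $a,b,G\in\D$.
\end{lemma}

\begin{proof}
For $0\ne r\in\kk[a,b]$, the formulas $G\mapsto G$, $H\mapsto H+rT$ define a nontrivial $\Ga$-action over $\kk(a,b)$. If $r$ is a common denominator of the finitely many coefficients that occur in the images of $x,y,z,u$ for $r=1$, then this action preserves $B$.
\end{proof}

\begin{lemma}\label{Lem:Known}
The algebra $\D$ contains $a,b,w,t$. If $d\ge2n$, it also contains $a^{d-n}p$ and $a^{d+1-2n}z$.
\end{lemma}

\begin{proof}
The first claim follows from Lemmas~\ref{Lem:Charts} and~\ref{Lem:Generic}. For the second, we substitute $\tilde P=a^dp-yt$ and use $(b+a^nw)y=b^2-a^{2n}w^2$ to get
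\begin{align}
bt+\tilde P&=a^nwt+a^dp,\label{eq:q1}\\
b^2t+(b+a^nw)\tilde P-a^dw&=a^{2n}w^2t+2a^{d+n}wp-a^{d+1}z.\label{eq:q2}
\end{align}
Together with $w$, each left-hand side generates $\kk(a,b)[w,t]$. The right-hand sides are divisible in $B$ by $a^n$ and by $a^{2n}$, respectively. By Lemma~\ref{Lem:Generic}, the quotients
\[wt+a^{d-n}p\qquad\text{and}\qquad w^2t+2w\,a^{d-n}p-a^{d+1-2n}z\]
lie in $\D$, and the claim follows.
\end{proof}

Since $a$ and $b$ are coprime, Lemma~\ref{Lem:Charts} gives an inclusion
\begin{equation}\label{eq:modb}
B/bB\subset(B/bB)_a=\kk[a^{\pm1},w,t].
\end{equation}
The following fact is well known in characteristic zero. We include a proof that works over any field.

\begin{lemma}\label{Lem:Fibre}
The hypersurface $\{v_{P,n}=0\}$ is isomorphic to $\A^3$.
\end{lemma}

\begin{proof}
We compute in the domain $B/bB$. The element $W=z-a^{n-1}wp$ satisfies $aW=w$, so that $y=-a^{n+1}W$ and $z-W=a^nWp$. Define polynomials $R_1,R_2$ in $z$ and $W$ by
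\[P(z)-P(W)=(z-W)R_1,\qquad P(z)R_1-P(W)P'(W)=(z-W)R_2.\]
By \eqref{eq:rel}, we have $y(t-a^du)=a^d(P(z)-P(W))$, whence $t=a^du-a^{d-1}pR_1$. Therefore
\[U=\frac{t+a^{d-1}P(W)P'(W)}{a^d}=u+a^nWuR_1-a^{n-1}WpR_2\]
lies in $B/bB$. The subring $C=\kk[a,W,U]$ has the same localisation at $a$ as $B/bB$. Modulo $a$, we have $W\equiv z$ and $U\in u+\kk[z]$, so the map $C/aC\to B/(a,b)$ is injective. These two facts give $C=B/bB$.
\end{proof}

\section{A degree function and additive group actions -- the proof of Theorem~\ref{Thm:Invariant}}\label{Sec:Degree}

In this section, we assume that $d\ge2n+1$. We set
\[\beta=\frac{nd}{d-1}\qquad\text{and}\qquad\eps=d+1-2\beta,\]
and note that
\begin{equation}\label{eq:ineq}
n<\beta\le n+\tfrac12\qquad\text{and}\qquad\eps\ge1.
\end{equation}
We grade the ring $\kk[a^{\pm1},b^{\pm1},w,t]$, which contains $B_b$, by
\[\deg a=-1,\qquad\deg b=-\beta,\qquad\deg w=n-\beta=-\frac n{d-1},\qquad\deg t=0.\]
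For $F\ne0$, we write $\bar F$ for its homogeneous part of highest degree, and $\deg F$ for that degree. The weights are chosen so that
\[y=b-a^nw\qquad\text{and}\qquad\Delta=yt+cw^d\]
are both homogeneous of degree $-\beta$. We put
\[\zeta=\Delta/a^{d+1}\qquad\text{and}\qquad S=\kk[a,b,w,t,\zeta].\]
As $\deg w>\deg a$, the leading form of $\tilde P$ is $cw^d$, and so $\bar p=a\zeta$. As $\deg(yp)=d-2\beta\ge0>\deg w$, we obtain $\bar z=-y\zeta$ and $\deg z=\eps$.

\begin{lemma}\label{Lem:Graded}
\leavevmode
\begin{enumerate}
\item\label{Gr1} Every nonzero $F\in B_b$ is a linear combination of monomials in $b^{\pm1},a,w,t,z$ of degree at most $\deg F$.
\item\label{Gr2} The leading forms of the elements of $B_b$ span $S_b$, which is thus the associated graded ring of $B_b$.
\item\label{Gr3} If $F\in B$ and $\deg F>0$, then $\bar F\in\zeta S$.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{Gr1}: Grade $\kk[b^{\pm1},a,w,t,Z]$ by setting $\deg Z=\eps$. The polynomial
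\[H=a^{d+1}Z+y(yt+\tilde P)-a^dw\]
vanishes at $Z=z$, by \eqref{eq:rel}. Since $\beta+n<d$, its leading form is $\bar H=a^{d+1}Z+y\Delta$. This form is irreducible, because $a$ does not divide $y\Delta$. It therefore generates the kernel of the substitution $Z\mapsto\bar z$.

By Lemma~\ref{Lem:Charts}, we may write $F=\Phi(z)$. The possible degrees of $\Phi$ lie in $\frac1{d-1}\mathbb Z$ and are at least $\deg F$, so we may choose $\Phi$ of minimal degree. If $\deg\Phi>\deg F$, then $\bar\Phi(\bar z)=0$, and so $\bar\Phi=\bar H\Psi$ for some $\Psi$. Then $\Phi-H\Psi$ represents $F$ and has smaller degree, which is impossible.

\ref{Gr2}: By \ref{Gr1}, the leading forms span $\kk[b^{\pm1},a,w,t,y\zeta]$. This ring contains $\Delta=a^{d+1}\zeta$, and the elements $a^{d+1}$ and $y$ generate its unit ideal. So it contains $\zeta$.

\ref{Gr3}: The ring $S$ is defined by the single irreducible equation $a^{d+1}\zeta=\Delta$. Hence $S/aS=\kk[b,w,t,\zeta]/(bt+cw^d)$ is a domain in which $b\ne0$, and it follows that $S_a\cap S_b=S$. Now $\bar F$ lies in $S_b$ by \ref{Gr2}, and in $S_a=\kk[a^{\pm1},b,w,t]$ because $F$ does. So $\bar F\in S$. Finally, $\zeta$ is the only one of the five generators of $S$ that has positive degree.
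\end{proof}

We shall use two standard facts about a nontrivial $\Ga$-action on an affine domain $A$ with ring of invariants $N$. Both hold in every characteristic (see for instance \cite{Cra}). First, every divisor in $A$ of a nonzero element of $N$ lies in $N$. Secondly, if $E$ is the fraction field of $N$, then $A\otimes_NE$ is a polynomial ring $E[s]$ in one indeterminate.

\begin{lemma}\label{Lem:Rigid}
No nontrivial $\Ga$-action on $S_b$ leaves both $b$ and $\zeta$ invariant.
\end{lemma}

\begin{proof}
Suppose that such an action exists. With the notation above, we have $S_b\subset E[s]$, and $E$ contains $K=\kk(b,\zeta)$. From the equation
\begin{equation}\label{eq:S}
a^{d+1}\zeta=yt+cw^d
\end{equation}
we see that $E(s)=K(a,w)$, with $a,w$ algebraically independent over $K$. So $E$ is a finitely generated extension of $K$ of transcendence degree one, and it admits a nonzero $K$-derivation $\delta$. We extend $\delta$ to $E(s)$ by $\delta s=0$ and set
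\[[f,g]=\delta f\cdot\partial_sg-\partial_sf\cdot\delta g.\]
The derivations $\delta$ and $\partial_s$ are linearly independent, so they form a basis of the $K$-derivations of $K(a,w)$. Hence $J=[a,w]$ is a nonzero element of $E[s]$. We have $[a,y]=-a^nJ$, and applying $[a,\,\cdot\,]$ to \eqref{eq:S} gives
\[y\cdot[a,t]=(a^nt-cdw^{d-1})\cdot J.\]

We claim that $y$ and $a^nt-cdw^{d-1}$ are coprime in $E[s]$. Otherwise, some $E$-homomorphism from $E[s]$ to an algebraic closure of $E$ kills both. The images of $a,w,t$ then satisfy
\[a^nw=b,\qquad a^{nd+d+1}\zeta=cb^d,\qquad a^nt=cdw^{d-1},\]
so they are algebraic over $K$. The image of $N\subset S_b$ is then algebraic over $K$ too. This is absurd, since the homomorphism is the identity on $N$ and $E$ is transcendental over $K$.

Consequently $y$ divides $J$, and so $ay$ divides the nonzero polynomial $[a,y]=-a^nJ$ in $E[s]$. But $\deg_s[a,y]\le\deg_sa+\deg_sy-1$, by the definition of the bracket. This is a contradiction.
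\end{proof}

\begin{remark}
In geometric terms, the logarithmic form $\frac{da}a\wedge\frac{dy}y$ is regular on the smooth locus of the surface over $K$ defined by \eqref{eq:S}. It prevents this surface from containing a cylinder.
\end{remark}

\begin{proposition}\label{Prop:Bounded}
Every element of $\D$ has degree at most $0$.
\end{proposition}

\begin{proof}
The elements of degree at most $0$ form a subalgebra. So it suffices to exclude a nontrivial $\Ga$-action on $B$ that leaves invariant both $b$ and some $F$ with $\deg F>0$.

Extend such an action to $B_b$, and write it as $G\mapsto\sum_i\varphi_i(G)T^i$. The linear maps $\varphi_i$ satisfy
\begin{equation}\label{eq:iter}
\varphi_0=\mathrm{id},\quad\varphi_i(GG')=\sum_{j=0}^i\varphi_j(G)\varphi_{i-j}(G'),\quad\varphi_i\varphi_j=\binom{i+j}i\varphi_{i+j},
\end{equation}
and only finitely many of them are nonzero on any given element. Let $\tau$ be the largest of the numbers $(\deg\varphi_i(g)-\deg g)/i$, where $g\in\{a,w,t,z\}$, $i\ge1$ and $\varphi_i(g)\ne0$. By \eqref{eq:iter} and Lemma~\ref{Lem:Graded}\ref{Gr1}, we have $\deg\varphi_i(G)\le\deg G+i\tau$ for all $G\in B_b$.

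Thus $\varphi_i$ induces a homogeneous map of degree $i\tau$ on the associated graded ring $S_b$. The induced maps inherit \eqref{eq:iter} and the finiteness property, so they define a $\Ga$-action on $S_b$. This action is nontrivial by the choice of $\tau$, and it leaves $b$ and $\bar F$ invariant. By Lemma~\ref{Lem:Graded}\ref{Gr3}, the element $\zeta$ divides $\bar F$, so it is invariant as well. This contradicts Lemma~\ref{Lem:Rigid}.
\end{proof}

The next lemma bounds the degree of a function from below in terms of its restriction to $L$. It is the point at which the lower coefficients of $P$ enter. The ring $\mathcal O(L)=\kk[z,u]$ has a basis formed by the elements $z^iP(z)^ju^l$ with $0\le i<d$ and $j,l\ge0$.

\begin{lemma}\label{Lem:Restriction}
Let $F\in B$. If $z^iP(z)^ju^l$ occurs in the expansion of $F|_L$ in this basis, then
\[\deg F\ge i\eps+jn+l(d\eps+\beta).\]
\end{lemma}

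\begin{proof}
In $B/aB=\kk[b,z,u]$, we have
\[p=bu+P(z),\qquad w=bp,\qquad t=-cb^{d-1}p^d.\]
We grade $(B/aB)_b=\kk[b^{\pm1},p,z]$ by giving $b,p,z$ the degrees $-\beta,n,\eps$, and denote the resulting degree function by $\deg_0$. The images of $b,w,t,z$ are homogeneous, and have the same degrees as these elements have in $B$. By Lemma~\ref{Lem:Graded}\ref{Gr1}, the image $F_0$ of $F$ therefore satisfies $\deg_0F_0\le\deg F$.

The elements $b^hz^ip^ju^l$ with $0\le i<d$ and $h,j,l\ge0$ form a basis of $\kk[b,z,u]$. Since $d\eps>n$, the leading form of $u=(p-P(z))/b$ is $-cz^d/b$. So the leading form of $b^hz^ip^ju^l$ is a nonzero multiple of $b^{h-l}z^{i+dl}p^j$, and these monomials are pairwise distinct. Hence $\deg_0F_0$ is the largest degree of a basis element that occurs in $F_0$. The terms with $h=0$ give the expansion of $F|_L$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{Thm:Invariant}$]
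The first assertion follows from Proposition~\ref{Prop:Bounded} and Lemma~\ref{Lem:Restriction}. If we had $B=\kk[b,F_1,F_2,F_3]$, the translations along the $F_i$ would give $\D=B$. So $v_{P,n}$ is not a variable.

By \cite[Lemma 3.1]{BP}, the triviality of $\pi_{P,n}$ near the origin and its triviality over $\A^2_*$ are each equivalent to $v_{P,n}$ being a $\kk[x]$-variable. So both fail. Finally, a bundle trivialised by a bivariable is trivial \cite[Theorem 2]{BP}.
\end{proof}

\section{Recovering \texorpdfstring{$n$ and $P$}{n and P} -- the proof of Theorem~\ref{Thm:Classification}}\label{Sec:Classification}

We keep the assumption $d\ge2n+1$ and the degree function of Section~\ref{Sec:Degree}. Let $Q$ have degree $e\ge2$, let $m\ge1$, and suppose that $v_{Q,m}\circ\phi=\lambda v_{P,n}+\mu$ is an equivalence. We denote by $a',b',w',t',p',z',u'\in B$ the pull-backs by $\phi$ of the corresponding elements attached to $(Q,m)$ in Section~\ref{Sec:Charts}. Since $\phi^*\D(v_{Q,m})=\D$, Lemma~\ref{Lem:Known} applies to them.

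\begin{lemma}\label{Lem:Plane}
We have $\phi(L)=L$, $\mu=0$ and $\deg a'\ge-1$.
\end{lemma}

\begin{proof}
The elements $a',b',w',t'$ lie in $\D$, so they are constant on $L$ by Theorem~\ref{Thm:Invariant}. We apply Lemma~\ref{Lem:Charts} to $(Q,m)$. If $a'|_L\ne0$, it shows that every function is constant on $L$. If $b'|_L\ne0$, it shows that $\mathcal O(L)$ is generated by $z'|_L$. Both are impossible, so $a'$ and $b'$ vanish on $L$. This gives $\phi(L)=L$ and $\mu=0$.

It follows that $(a',b)=(a,b)$. Hence $a'=ha$ in the domain $B/bB$, for some unit $h$. By \eqref{eq:modb}, we have $h=h_0a^i$ with $h_0\in\kk^*$ and $i\in\mathbb Z$. As $a$ is not invertible in $B/bB$, we get $i=0$. So the monomial $a$ occurs in the expansion of $a'$ in $\kk[a^{\pm1},b,w,t]$, and $\deg a'\ge-1$.
\end{proof}

\begin{proposition}\label{Prop:Recover}
If $e\ge2m+1$, then $e=d$ and $m=n$. Moreover, there exist $\alpha,\kappa\in\kk^*$ and $\gamma\in\kk$ such that $Q(\alpha z+\gamma)-\kappa P(z)$ has degree at most $(d-n)/\eps$.
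\end{proposition}

\begin{proof}
By Lemma~\ref{Lem:Known} and Proposition~\ref{Prop:Bounded}, the elements $a'^{\,e-m}p'$ and $a'^{\,e+1-2m}z'$ have degree at most $0$. Since $\deg a'\ge-1$, we obtain
\begin{equation}\label{eq:upper}
\deg p'\le e-m\qquad\text{and}\qquad\deg z'\le e+1-2m.
\end{equation}
As $\phi(L)=L$, the restrictions of $z'$ and $u'$ are coordinates on $L$. Writing $\xi=z'|_L$, we also have $p'|_L=Q(\xi)$. We now compare \eqref{eq:upper} with Lemma~\ref{Lem:Restriction}, recalling that $\eps\ge1$.

If $\xi$ involved $u$, then $Q(\xi)$ would have degree at least $e$ in $u$. This would give $\deg p'\ge e(d\eps+\beta)>e-m$. So $\xi\in\kk[z]$. Being a variable of $\kk[z,u]$, it has the form $\xi=\alpha z+\gamma$ with $\alpha\ne0$.

If $e<d$, then the basis element $z^e$ occurs in $Q(\xi)$, and $\deg p'\ge e\eps>e-m$. So $e\ge d$. The hypotheses are symmetric in $(P,n)$ and $(Q,m)$, so $e=d$.

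The basis element $z$ occurs in $\xi$, whence
\[d+1-2\beta=\eps\le\deg z'\le d+1-2m.\]
By \eqref{eq:ineq}, this gives $m\le\beta\le n+\frac12$. So $m\le n$, and $m=n$ by symmetry.

Finally, write $Q(\xi)=\kappa P(z)+r(z)$ with $\kappa\in\kk^*$ and $r$ of degree less than $d$. This is the expansion of $p'|_L$ in the basis of Lemma~\ref{Lem:Restriction}. So $i\eps\le\deg p'\le d-n$ whenever $z^i$ occurs in $r$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{Thm:Classification}$]
\ref{Cl1}: This is part of Proposition~\ref{Prop:Recover}.

\ref{Cl2}: If $d\ge\max(3n,4)$, then $d-1>2n$. Therefore
\[2\eps-(d-n)=(d-3n)+\Bigl(2-\frac{4n}{d-1}\Bigr)>0,\]
and the bound in Proposition~\ref{Prop:Recover} is smaller than $2$.

\ref{Cl3}: Suppose that the two polynomials are equivalent, so that $m=n$ and $\deg Q=d$. If $d=3$, then $P=Q=z^3$. If $d\ge4$, we apply \ref{Cl2}. The coefficient of $z^{d-1}$ gives $d\alpha^{d-1}\gamma=0$, so $\gamma=0$. The coefficient of $z^d$ gives $\kappa=\alpha^d$. As $P$ and $Q$ have no terms of degree at most $1$, we conclude that $Q(\alpha z)=\alpha^dP(z)$.

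Conversely, assume that this equality holds. Choose $\rho\in\kk^*$ with $\rho^n=\alpha^d$, and put $\lambda=\rho^{n+1}/\alpha$. Then
\[v_{P,n}\Bigl(\rho x,\ \lambda y,\ \frac z\alpha,\ \frac u{\lambda\rho^n}\Bigr)=\lambda\, v_{Q,n}(x,y,z,u).\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{Cor:Moduli}$]
The first assertion combines Theorems~\ref{Thm:Invariant} and~\ref{Thm:Classification} with \cite[Proposition 2.3]{BP}.

The hypersurfaces are isomorphic to $\A^3$ by Lemma~\ref{Lem:Fibre}. Their equations are irreducible, so an automorphism sends one onto another exactly when it is an equivalence with $\mu=0$. By Lemma~\ref{Lem:Plane}, every equivalence has this property. This proves the second assertion.

By \cite[Theorem 1]{BP}, an isomorphism between the bundles $X_{f_{P,n}}$ and $X_{f_{Q,n}}$ is an automorphism $\phi$ of $\A^4\setminus L$ such that $\pi_{Q,n}\circ\phi=\pi_{P,n}$. Since $L$ has codimension two, $\phi$ extends to an automorphism of $\A^4$, which is an equivalence. This proves the third assertion.
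\end{proof}

\begin{remark}\label{Rem:Partial}
Since $\eps\ge1$, the bound in Proposition~\ref{Prop:Recover} is at most $d-n$. So in the whole range $d\ge2n+1$, the class of $v_{P,n}$ determines $P$ modulo terms of degree at most $d-n$, up to a scalar and an affine substitution.
\end{remark}

\section{The polynomials \texorpdfstring{$v_{P,n}$}{v(P,n)} for small degrees}\label{Sec:Small}

We now drop the assumption $d\ge2n+1$. The next result shows that, for the first assertion of Theorem~\ref{Thm:Invariant}, this assumption is optimal up to the single value $d=2n$.

\begin{proposition}\label{Prop:Small}
If $d\le2n-1$, then some element of $\D(v_{P,n})$ restricts to $z$ on $L$. In particular, $v_{P,n}$ is not equivalent to any $v_{Q,m}$ with $\deg Q\ge2m+1$.
\end{proposition}

\begin{proof}
The right-hand side of \eqref{eq:q2} is now divisible by $a^{d+1}$. By Lemma~\ref{Lem:Generic}, the quotient
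\[a^{2n-d-1}w^2t+2a^{n-1}wp-z\]
lies in $\D$. It restricts to $-z$ on $L$, because $w$ vanishes there.

An equivalence with $v_{Q,m}$ would preserve $L$, by Lemma~\ref{Lem:Plane} with the roles of the two polynomials exchanged. This would contradict Theorem~\ref{Thm:Invariant}.
\end{proof}

The first V\'en\'ereau polynomial lies on the boundary $d=2n$. The substitution in the following example is taken from \cite[Section 4]{BP}, where it serves to lower the degree of the transition function.

\begin{example}
Let $P=z^2$ and $n=1$, and suppose that $\eta\in\kk$ satisfies $5\eta^2+5\eta+1=0$. Put $\theta=1+2\eta$ and $w_1=w+\eta at$, and consider
\[q=\frac{b^2t+bw_1^2-a^2w_1+\theta aw_1^3}{a^3}.\]
Using $bt=a^2p-w^2+awt$ and $bp-w=a(wp-z)$, one finds
\[q=-z-\eta t+(1+\theta)wp+\eta^2(1+3\theta)wt^2+\eta^2apt+\theta\eta^3at^3\in B.\]
The elements $q$ and $w_1$ generate $\kk(a,b)[w,t]$, so $q\in\D$ by Lemma~\ref{Lem:Generic}. Moreover $q|_L=-z$, since $a$, $w$ and $t$ vanish on $L$.
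\end{example}

So the obstruction of Theorem~\ref{Thm:Invariant} vanishes for the first V\'en\'ereau polynomial over $\mathbb C$. We do not know whether this polynomial is a variable.

\end{document}
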